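# An affine capacity for lattices: linear flatness, the sharp Kannan–Lovász inequality, and Minkowski's conjecture on linear forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the covering radius of a convex body by an affine capacity, and bound this capacity sharply by the volumes of the lattice projections of the body. This proves the subspace flatness conjecture with the optimal constant $1+\frac12+\dots+\frac1n$, and shows that the flatness constant is at most $8n/\pi$. Combining the method with a covering theorem of Solan, we prove Minkowski's conjecture on the product of $n$ inhomogeneous linear forms for all $n$, including its equality case.

## 1. Introduction

Let $K\subset\mathbb R^n$ be a convex body and $\Lambda$ a lattice of rank $n$. The *covering radius* is
$$\mu(K,\Lambda)=\min\{r\ge0:\ rK+\Lambda=\mathbb R^n\}.$$
A *lattice projection of rank* $k\ge1$ is a linear map $p:\mathbb R^n\to\mathbb R^k$ with $p\Lambda=\mathbb Z^k$. The *lattice width* $w(K,\Lambda)$ is the least length of $pK$ over projections of rank one. Comparing volumes gives
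$$\mu(K,\Lambda)\ \ge\ \mu_{KL}(K,\Lambda):=\sup_{k,p}\ \operatorname{vol}_k(pK)^{-1/k}.$$

### Previous results

**Subspace flatness.** Kannan and Lovász [KL] proved $\mu\le n\,\mu_{KL}$ and found a simplex with $\mu/\mu_{KL}=\sum_{i\le n}1/i$. The subspace flatness conjecture, stated by Dadush [Da] and attributed by him to [KL], asserts that the ratio is always $O(\log n)$. Reis and Rothvoss [RR] proved $O(\log^3n)$. The best previous bound is $O(\log^{3/2}n)$, due to Letwin, Reis and Rothvoss [LRR].

**Flatness.** Khinchine's flatness constant $\operatorname{Flt}(n)=\sup\mu w$ is the supremum of the lattice widths of convex bodies without interior lattice points. It has long been conjectured to be $O(n)$. Known bounds include $O(n^2)$ [KL] and $O(n\log^2n)$ [RR], and the best previous one is $O(n\sqrt{\log n})$ [LRR]. Mayrhofer, Schade and Weltge [MSW] proved $\operatorname{Flt}(n)\ge2n-o(n)$.

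**Minkowski's conjecture.** It asserts that every translate of a lattice of covolume one contains a point with $|x_1\cdots x_n|\le2^{-n}$. It was known for $n\le10$, by work of Minkowski, Remak, Dyson, Skubenko, McMullen, Hans-Gill–Raka–Sehmi and Kathuria–Raka; see [Mc, KR]. The classical bound in general dimension is Chebotarev's $2^{-n/2}$.

### New results

**Theorem 1.** Let $a_1,\dots,a_n>0$. Suppose that $k!\operatorname{vol}_k(pK)\ge a_1\cdots a_k$ for every $k$ and every lattice projection $p$ of rank $k$. Then
$$\mu(K,\Lambda)\le\frac1{a_1}+\dots+\frac1{a_n}.$$

If $a_1\le\dots\le a_n$, equality holds for $\Lambda=\mathbb Z^n$ and $K=\operatorname{conv}(0,a_1e_1,\dots,a_ne_n)$. The hypothesis holds for this simplex because $p$ has a nonzero integer $k\times k$ minor. Covering the points just below $(1,\dots,1)$ requires $r\ge\sum1/a_i$.

**Corollary 2.** We have $\mu\le(1+\frac12+\dots+\frac1n)\,\mu_{KL}$. The constant is optimal for every $n$.

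**Corollary 3.** We have $\operatorname{Flt}(n)\le8n/\pi$. For centrally symmetric $K$, we have $\mu w\le4n/\pi$.

Remark 11 shows that recent preprints on Mahler's conjecture sharpen Corollary 3 to $\operatorname{Flt}(n)=(2-o(1))n$. Nothing else here depends on those preprints.

Let $\Delta$ be the group of positive diagonal matrices of determinant one.

**Theorem 4.** Let $\Lambda$ have covolume one and let $t\in\mathbb R^n$. Then $\Lambda+t$ contains a point with $|x_1\cdots x_n|\le2^{-n}$. It contains a point with strict inequality unless $\Lambda+t=g(\mathbb Z+\frac12)^n$ for some $g\in\Delta$.

In particular, a totally real number field of degree $n$ and discriminant $d$ has Euclidean minimum at most $2^{-n}\sqrt d$.

### Method and sources

Hong and Ye [HY] place a capacity between the volume of a body and a quantity built from its projection body. Their capacity is the infimum of an affine invariant, asymmetric energy over test functions. They bound it above using test functions whose level sets are the dilates $sK$.

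For lattices we prove a similar chain,
$$\mu_{KL}\ \le\ \mu\ \le\ \operatorname{Cap}\ \le\ \sum 1/a_i .$$
Our capacity differs from theirs. Our test functions live on a complex torus. Their energy is measured by the asymmetric gauge of $K$, and they are adapted to the dilates $sK$. Affine invariance means that $K$ is never compared with an ellipsoid.

The test functions are built with ideas from birational geometry:

- cutting down log canonical centres, as in work on Fujita's freeness conjecture [AS, Ka, Ha];
- basis-type divisors [FO];
- bases adapted to two filtrations, and the uniqueness of a minimal destabilizing centre [AZ, Zh].

Lattice width was related to positivity on toric varieties in [AI]. Section 6 follows the topological strategy of McMullen [Mc], Shapira–Weiss [SW] and Solan [So].

## 2. Tools

Let $T=\operatorname{Hom}(\Lambda,\mathbb C^*)\cong(\mathbb C^*)^n$, with identity $e$. Its coordinate ring $R$ consists of the Laurent polynomials $\sum_{x\in\Lambda}c_xz^x$.

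A *valuation* means the order of vanishing $v$ along a prime divisor $E$ of a smooth variety $Y$ with a proper birational morphism $Y\to T$. Its *centre* $Z(v)$ is the image of $E$. Its *log discrepancy* $A(v)\ge1$ is one plus the order of the Jacobian of $Y\to T$ along $E$. For $f\in R$, we have $v(f)>0$ exactly when $f$ vanishes on $Z(v)$.

A *divisor* means a finite sum $D=\sum c_i\operatorname{div}f_i$ with real $c_i\ge0$ and nonzero $f_i\in R$. Put $v(D)=\sum c_iv(f_i)$. The divisor is *log canonical* (lc) if $v(D)\le A(v)$ for all $v$. It is *lc at $e$* if this holds whenever $e\in Z(v)$. If $D$ is lc and $v(D)=A(v)$, then $Z(v)$ is an *lc centre* of $D$.

We use the following known facts. For (F1)–(F3), see [Ko] and [La, Chapter 9].

**(F1)** Being lc, or lc at $e$, can be tested on the finitely many exceptional divisors and strict transforms of components of $D$ on one log resolution. An lc divisor has finitely many lc centres.

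**(F2)** Give local coordinates at $e$ positive weights $b_1,\dots,b_n$. Let $\nu(f)$ be the least weight of a monomial in the Taylor series of $f$. If $D$ is lc at $e$, then $\nu(D)\le\sum b_i$.

**(F3)** For nonzero ideals $\mathfrak a_i$, numbers $c_i\ge0$ and $z\in T$, the following are equivalent:

- $\sum c_iv(\mathfrak a_i)<A(v)$ whenever $z\in Z(v)$;
- the multiplier ideal $\mathcal J(\prod\mathfrak a_i^{c_i})$ is trivial at $z$;
- $\prod|\mathfrak a_i|^{-2c_i}$ is integrable near $z$, where $|\mathfrak a|^2$ is the sum of the squared moduli of generators.

**(F4)** (Summation formula of Takagi and Jow–Miller [JM].) For nonzero ideals and $\alpha,\beta>0$,
$$\mathcal J\big((\mathfrak a_1+\mathfrak a_2)^\alpha\mathfrak b^\beta\big)=\sum_{0\le s\le\alpha}\mathcal J\big(\mathfrak a_1^{\alpha-s}\mathfrak a_2^{s}\mathfrak b^\beta\big).$$

**(F5)** (Hörmander's theorem, see [De, §5].) Let $\omega$ be a Kähler form on a Stein $n$-fold, and let $\varphi$ be plurisubharmonic with $i\partial\bar\partial\varphi\ge\omega$. Every $\bar\partial$-closed $(n,1)$-form that is square integrable with weight $e^{-\varphi}$ equals $\bar\partial\beta$ for an $(n,0)$-form $\beta$ with $\int|\beta\wedge\bar\beta|\,e^{-\varphi}<\infty$.

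**Lemma 5.** Let $f,g,f+g\in R$ be nonzero and let $c\ge0$. If $D+c\operatorname{div}(f+g)$ is lc at $e$, then so is $D+(c-s)\operatorname{div}f+s\operatorname{div}g$ for some $s\in[0,c]$.

*Proof.* We may assume $c>0$. For small $\varepsilon>0$, choose a divisor with rational coefficients between $(1-2\varepsilon)D$ and $(1-\varepsilon)D$, and write it as $\beta\operatorname{div}h$. Since $f+g\in(f,g)$, the ideal $\mathcal J((f,g)^{(1-\varepsilon)c}h^\beta)$ is trivial at $e$ by (F3).

By (F4), some $\mathcal J(f^{(1-\varepsilon)c-s_\varepsilon}g^{s_\varepsilon}h^\beta)$ is trivial at $e$. Let $\varepsilon\to0$ along a sequence for which $s_\varepsilon$ converges, and pass to the limit in the inequalities of (F3). ∎

The next lemma is due to Kawamata [Ka]. We include a short proof.

**Lemma 6.** If an lc divisor $D$ has lc centres through $e$, then one of them is contained in all the others through $e$.

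*Proof.* Let $\mathfrak p$ be the union of the prime ideals of these finitely many centres. By (F1), a nonzero $f$ lies outside $\mathfrak p$ exactly when $D+c\operatorname{div}f$ is lc at $e$ for some $c>0$. By Lemma 5, $\mathfrak p$ is closed under addition, so it is an ideal. By prime avoidance it equals one of the primes. ∎

## 3. The capacity

The quantities $\mu$, $\mu_{KL}$ and $w$ do not change when $K$ is translated, so assume $0\in\operatorname{int}K$. Let $h_K$ be the support function and $\|x\|_K=\min\{s\ge0:x\in sK\}$ the gauge. For nonzero $f=\sum c_xz^x$, put
$$\deg_Kf=\max\{\|x\|_K:c_x\neq0\}.$$

Call $\sum c_i\log|f_i|$ a *test function* if $\sum c_i\operatorname{div}f_i$ is lc and has $\{e\}$ as an lc centre. Define
$$\operatorname{Cap}(K,\Lambda)=\inf\Big\{\sum c_i\deg_Kf_i:\ \sum c_i\log|f_i|\text{ is a test function}\Big\}.$$
This is unchanged when one invertible linear map is applied to both $K$ and $\Lambda$.

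**Proposition 7.** We have $\mu(K,\Lambda)\le\operatorname{Cap}(K,\Lambda)$.

*Proof.* Take $\Lambda=\mathbb Z^n$. Fix a test function with divisor $D$, and put $r=\sum c_i\deg_Kf_i$. Let $v$ have centre $\{e\}$ and satisfy $v(D)=A(v)$. We show that every translate $t+rK$ meets $\mathbb Z^n$.

Let $0<\varepsilon<1$ and $\delta=\varepsilon/A(v)$. Write $\xi=(\log|z_j|)_j$ and set
$$\varphi=(1-\delta)\sum_i c_i\log|f_i|^2+\varepsilon\log\sum_j|z_j-1|^2+\varepsilon\log(1+|z|^2)+2\langle t,\xi\rangle .$$
All four terms are plurisubharmonic on $T$, and the third is a Kähler potential. By (F3), $e^{-\varphi}$ is locally integrable on $T\setminus\{e\}$. It is not integrable near $e$, because
$$(1-\delta)v(D)+\varepsilon v(\mathfrak m_e)\ge A(v).$$

Let $\chi$ be smooth, compactly supported and equal to $1$ near $e$. Apply (F5) to $\bar\partial\chi\wedge\bigwedge_j dz_j/z_j$. This gives a function $u$ with $\bar\partial u=\bar\partial\chi$ and $\int_T|u|^2e^{-\varphi}<\infty$, the integral being taken against Haar measure. Near $e$ the function $u$ is holomorphic, so it must vanish at $e$. Hence $G=\chi-u$ is holomorphic on $T$ and is not zero.

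We have $\log|f|\le(\deg_Kf)\,h_K(\xi)+O(1)$. Therefore $\varphi\le2h_P(\xi)+O(1)$, where $P=t+rK+2\varepsilon B_2^n$. It follows that $\int_T|G|^2e^{-2h_P(\xi)}<\infty$.

Let $z^x$ occur in the Laurent series of $G$. Parseval's identity in the angular variables gives
$$\int_{\mathbb R^n}e^{2\langle x,\xi\rangle-2h_P(\xi)}\,d\xi<\infty .$$
Thus $x\in P$, since otherwise the exponent would be positive on an open cone. Now let $\varepsilon\to0$. ∎

## 4. Systems of basis divisors

For a finite nonempty $S\subset\Lambda$, let $V_S=\operatorname{span}\{z^x:x\in S\}$. A *basis divisor* of $S$ is $\operatorname{div}(f_1\cdots f_{|S|})$, where the $f_i$ form a basis of $V_S$. Let $\sigma_S(v)$ be the maximum of $v$ over basis divisors of $S$.

A basis is *adapted* to a chain of subspaces if each subspace is spanned by part of the basis. It is adapted to $v$ if it is adapted to the chain $\{f\in V_S:v(f)\ge j\}$, $j\ge0$. Every basis adapted to $v$ attains $\sigma_S(v)$. We repeatedly use the linear algebra fact that **any two chains of subspaces have a common adapted basis**.

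A *system* is a finite family $\mathcal S=(S_i,\theta_i)$ of such sets with weights $\theta_i\ge0$. A *divisor of $\mathcal S$* is a sum $\sum\theta_iD_i$, where $D_i$ is a basis divisor of $S_i$. The system is *admissible* if all its divisors are lc, that is, if
$$\sum_i\theta_i\sigma_{S_i}(v)\le A(v)\quad\text{for all }v.\tag{1}$$
For an admissible system, a valuation attaining equality in (1) is called *critical*, and so is its centre.

**Lemma 8.** For fixed sets $S_i$, finitely many of the inequalities (1) imply all the others for all $\theta\ge0$. Thus the admissible weights form a polyhedron.

*Proof.* Tuples of bases are parametrized by a variety. Over the generic point of any irreducible subvariety, take a log resolution of the sum of the universal basis divisors. By generic smoothness, it spreads out to fibrewise log resolutions over a dense open subset, with the same multiplicities and discrepancies.

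By Noetherian induction, we can therefore choose a log resolution for every tuple $(D_i)$ so that the valuations tested in (F1) produce only finitely many vectors $(A(v),v(D_1),v(D_2),\dots)$ in total. Choose one valuation realizing each vector. If (1) holds for these valuations, every divisor of the system is lc. ∎

**Lemma 9.** Suppose an admissible system has a critical valuation. Then there is a critical centre $H\ni e$ contained in every critical centre through $e$. Moreover, $H$ is a proper subtorus of $T$.

*Proof.* Translations of $T$ preserve log discrepancies and each space $V_S$, so they permute the critical centres. Choose a critical centre $H$ through $e$ of least dimension.

Let $Z$ be another critical centre through $e$. Choose bases adapted to two critical valuations with centres $H$ and $Z$. The resulting divisor $D$ is lc, and both $H$ and $Z$ are lc centres of $D$. By Lemma 6, $D$ has an lc centre through $e$ inside $H\cap Z$. Every lc centre of $D$ is critical, so minimality gives $H\subset Z$.

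Apply this to $Z=h^{-1}H$ with $h\in H$. Comparing dimensions gives $H=h^{-1}H$. So $H$ is a closed irreducible subgroup. ∎

We call $H$ the *core* of the system. If there is no critical valuation, the core is defined to be $T$. The characters trivial on $H$ form a primitive sublattice $W\subset\Lambda$, and $\Lambda/W$ is the character lattice of $H$.

**Proposition 10.** If an admissible system has core $\{e\}$, then for every convex body $K$ with $0\in\operatorname{int}K$,
$$\mu(K,\Lambda)\le\operatorname{Cap}(K,\Lambda)\le\sum_i\theta_i\sum_{x\in S_i}\|x\|_K .$$

*Proof.* Let $v$ be critical with centre $\{e\}$. Choose a basis of each $V_{S_i}$ adapted both to $v$ and to the chain $V_{S_i\cap sK}$, $s\ge0$. The first condition makes the weighted sum of logarithms a test function. By the second, the degrees of the basis elements are the numbers $\|x\|_K$ for $x\in S_i$. ∎

## 5. Proof of Theorem 1 and its corollaries

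Fix $\eta>0$.

### Step 1: choosing the sets

Let $\tau_k(N)$ be the sum of the $N$ smallest values, with multiplicity, of $\sum_{l\le k}y_l/a_l$ on $\mathbb Z_{\ge0}^k$. The number of values at most $s$ is asymptotic to $a_1\cdots a_ks^k/k!$. Hence
$$\tau_k(N)\sim\frac k{k+1}\,N\Big(\frac{k!\,N}{a_1\cdots a_k}\Big)^{1/k}\qquad(N\to\infty).\tag{2}$$

For each lattice projection $p$ of rank $k$, there is a finite set $S\subset\Lambda$ with $|S|\ge2$ on which $p$ is injective and for which
$$\sum_{x\in S}\|x\|_K\le(1+\eta)\,\tau_k(|S|).\tag{3}$$

To see this, lift each $y\in\mathbb Z^k\cap m\,pK$ to one point $x\in\Lambda$ with $\|x\|_K\le\|y\|_{pK}+O(1)$. This is possible because $\Lambda\cap\ker p$ has full rank in $\ker p$. As $m\to\infty$, the resulting set satisfies
$$|S|\sim m^k\operatorname{vol}_k(pK),\qquad \sum_{x\in S}\|x\|_K\sim\frac k{k+1}\,m|S|.$$
By (2) and the hypothesis of the theorem, (3) holds for large $m$. No uniformity in $p$ is needed.

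### Step 2: shrinking the core to a point

Start with the empty system $\mathcal S_0$, whose core is $H_0=T$. Suppose that $\mathcal S_j=(S_i,\theta_i)_{0\le i<j}$ is admissible and that its core $H_j$ has dimension $k_j>0$.

Choose $S_j$ as in Step 1 for the projection of $\Lambda$ onto the character lattice of $H_j$. Distinct characters are linearly independent, so no nonzero element of $V_{S_j}$ vanishes on $H_j$.

Form $\mathcal S_{j+1}$ by adding $S_j$ with the largest weight $\theta_j$ that keeps the system admissible. This weight is finite because $V_{S_j}$ contains a nonzero nonunit. By Lemma 8, $\mathcal S_{j+1}$ has a critical valuation $v$ with $\sigma_{S_j}(v)>0$. After translation we may assume $e\in Z(v)$.

Some nonzero element of $V_{S_j}$ vanishes on $Z(v)$, and hence on the new core $H_{j+1}$. Thus $H_{j+1}\neq H_j$. Valuations critical for $\mathcal S_j$ remain critical, so $H_{j+1}\subset H_j$.

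After $r\le n$ steps we obtain
$$T=H_0\supsetneq H_1\supsetneq\dots\supsetneq H_r=\{e\}.$$
Proposition 10 and (3) give
$$\mu(K,\Lambda)\le\operatorname{Cap}(K,\Lambda)\le(1+\eta)\sum_{j<r}\theta_j\,\tau_{k_j}(|S_j|).\tag{4}$$

### Step 3: bounding the weights

Choose a basis of $\Lambda$ such that $H_j=\{z:z_l=1\text{ for }l>k_j\}$ for every $j$. Let $\nu$ be the weighted order at $e$ in which $z_l-1$ has weight $1/a_l$.

For fixed $j$, write $\bar f=f(z_1,\dots,z_{k_j},1,\dots,1)\in R$. The map $f\mapsto\bar f$ is injective on $V_{S_j}$. List the monomials in $z_1-1,\dots,z_{k_j}-1$ by increasing weight, breaking ties arbitrarily. Gaussian elimination gives a basis of $V_{S_j}$ whose images have distinct first monomials. If $F_j$ is the product of this basis, then
$$\nu(\bar F_j)\ge\tau_{k_j}(|S_j|).\tag{5}$$
Put $G_j=\sum_{j\le i<r}\theta_i\operatorname{div}\bar F_i$.

**Claim.** For $0\le j\le r$ and every divisor $D$ of $\mathcal S_j$, the divisor $D+G_j$ is lc at $e$.

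For $j=r$ this follows from admissibility. Assume the claim for $j+1$. Then
$$D+\theta_j\operatorname{div}F_j+G_{j+1}\ \text{ is lc at } e\tag{6}$$
for every divisor $D$ of $\mathcal S_j$. If $F_j=\bar F_j$, as happens for $j=0$, we are done.

Otherwise, $h=F_j-\bar F_j$ is nonzero and vanishes on $H_j$. Let $v_j$ be critical for $\mathcal S_j$ with centre $H_j$, and let $v$ be any valuation with $e\in Z(v)$. Choose a divisor $D'$ of $\mathcal S_j$ from bases adapted to both $v$ and $v_j$. By (6) and Lemma 5,
$$D'+(\theta_j-s)\operatorname{div}\bar F_j+s\operatorname{div}h+G_{j+1}$$
is lc at $e$ for some $s\in[0,\theta_j]$. Since $v_j(D')=A(v_j)$ and $v_j(h)>0$, we must have $s=0$. Hence, for every divisor $D$ of $\mathcal S_j$,
$$v(D+G_j)\le v(D'+G_j)\le A(v).$$
This proves the claim.

In particular $G_0$ is lc at $e$. By (5) and (F2),
$$\sum_{j<r}\theta_j\,\tau_{k_j}(|S_j|)\le\nu(G_0)\le\sum_{l=1}^n\frac1{a_l}.$$
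Combine this with (4) and let $\eta\to0$. Theorem 1 follows. ∎

### The corollaries

*Proof of Corollary 2.* Apply Theorem 1 with $a_i=i/\mu_{KL}$. The simplex $\operatorname{conv}(0,e_1,2e_2,\dots,ne_n)$ has $\mu_{KL}=1$ and attains equality. ∎

*Proof of Corollary 3.* Let $p$ have rank $k$, and put $C=pK-pK$ and $w=w(K,\Lambda)$. Every nonzero $\xi\in\mathbb Z^k$ satisfies $h_C(\xi)\ge w$. Minkowski's first theorem therefore gives
$$\operatorname{vol}_k(C^\circ)\le(2/w)^k.\tag{7}$$
Kuperberg's inequality [Ku] gives $\operatorname{vol}_k(C)\operatorname{vol}_k(C^\circ)\ge\pi^k/k!$. The Rogers–Shephard inequality [RS] gives $\operatorname{vol}_k(C)\le4^k\operatorname{vol}_k(pK)$. Thus
$$k!\operatorname{vol}_k(pK)\ge(\pi w/8)^k,$$
and Theorem 1 applies with all $a_i=\pi w/8$. For symmetric $K$, replace $4^k$ by $2^k$. ∎

**Remark 11.** The preprint [OA] proves the symmetric Mahler inequality $\operatorname{vol}_k(C)\operatorname{vol}_k(C^\circ)\ge4^k/k!$. Using it in place of Kuperberg's inequality gives $\mu w\le n$ for symmetric bodies, with equality for the cross-polytope and $\mathbb Z^n$.

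Lian and Xue [LX] deduce from [OA] that $\operatorname{vol}_k(Q)\operatorname{vol}_k((Q-Q)^\circ)\ge(k+1)/k!$ for every convex body $Q\subset\mathbb R^k$. Together with (7), this allows $a_i=w/2$, so $\operatorname{Flt}(n)\le2n$. Granting these two preprints, [MSW] then yields $\operatorname{Flt}(n)/n\to2$.

## 6. Minkowski's conjecture

The case $n=1$ is trivial, so let $n\ge2$. Let $B$ be the unit ball of the $\ell_1$ norm. We use the following theorem of Solan [So, Theorem 1.4], which extends one of McMullen.

**(F6)** Let $\mathcal U$ be an open cover of $\mathbb R^d$ such that the convex hulls of its members form a locally finite family. Suppose that whenever $k\le d$ distinct members intersect, the group of translations preserving the convex hull of their intersection has dimension at most $d-k$. Then some $d+1$ members have a common point.

**Proposition 12.** Let $\Lambda$ have covolume one. The closure of the orbit $\Delta\Lambda$ contains a lattice $L_*$ such that, for every convex body $K$ with $0\in\operatorname{int}K$,
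$$\mu(K,L_*)\le\frac{n+1}{2\operatorname{vol}B}\int_B\|x\|_K\,dx.\tag{8}$$
For $K=B$ the right side equals $n/2$.

*Proof.* Fix an integer $m\ge4$. For a lattice $L$ of covolume one, let $\lambda=\lambda(L)$ be the least $\ell_1$ norm of a nonzero vector. Minkowski's first theorem gives $\lambda\le n$. Put
$$S_s=L\cap s\lambda B\qquad(m\le s\le m+1).$$
Let $\rho_S$ be the Lebesgue measure of $\{s:S_s=S\}$. Consider the system $(S,c\rho_S)_S$ on the torus of $L$, where $c=c(L)$ is the largest number for which it is admissible.

By Lemma 8, $0<c<\infty$ and there is a critical valuation. So the characters trivial on the core form a nonzero primitive sublattice $W(L)\subset L$.

**Step 1: $W(gL)\subset gW(L)$ for all $g\in SL_n(\mathbb R)$ near the identity.**

Identify $gL$ with $L$ through $g$. For $g$ near the identity only finitely many sets $S$ occur, and the numbers $\rho_S$ depend continuously on $g$. By Lemma 8, so does $c$. Thus the weight vector $\theta(g)$ moves continuously in a fixed polyhedron of admissible weights.

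The weights at which a given valuation is critical form a face of this polyhedron, possibly empty. There are finitely many faces, and they are closed. So for $g$ near the identity, every face containing $\theta(g)$ contains $\theta(I)$.

Hence every valuation critical for $gL$ is critical for $L$. By Lemma 9, the core for $L$ lies in the core for $gL$. Taking annihilators gives the assertion.

**Step 2: the covolume of $W(L)$ in its span is bounded in terms of $n$ and $m$.**

In this step, "bounded" means bounded in terms of $n$ and $m$. Let $L'=L\cap\operatorname{span}S_{m+1}$. Its successive minima lie between $\lambda$ and $(m+1)\lambda$. A reduced basis $b_1,\dots,b_d$ of $L'$ therefore has $\|b_i\|_1/\lambda$ bounded, and the points of $S_{m+1}$ have bounded coordinates in it.

Extend this basis to a basis of $L$. All sets of the system are now subsets of one fixed finite box in $\mathbb Z^n$. Apply Lemma 8 to the list of all nonempty subsets of the box. The core depends only on which faces of the resulting polyhedron contain the weight vector. So in these coordinates there are only finitely many possibilities for $W(L)$.

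Each divisor of the system is invariant under the connected subtorus annihilating $L'$. So is each of its finitely many lc centres. The core therefore contains this subtorus, which means that $W(L)\subset L'$.

Thus $W(L)$ has a basis of bounded integer combinations of $b_1,\dots,b_d$. Since $\lambda\le n$, the assertion follows.

**Step 3: for some $g\in\Delta$, the core for $g\Lambda$ is $\{e\}$.**

Suppose not. Then $\Gamma(g)=g^{-1}W(g\Lambda)$ is a proper nonzero primitive sublattice of $\Lambda$ for every $g\in\Delta$. Taking logarithms, identify $\Delta$ with the $(n-1)$-dimensional Euclidean space of trace-zero diagonal matrices.

By Step 1, choose $r(g)\in(0,1]$ such that $\Gamma(g')\subset\Gamma(g)$ whenever $\operatorname{dist}(g,g')<2r(g)$. Let $U_\Gamma$ be the union of the open balls with centre $g$ and radius $r(g)$, over all $g$ with $\Gamma(g)=\Gamma$. These sets cover $\Delta$.

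If two of the balls meet, their centres are at distance less than twice the larger radius. So if $U_\Gamma$ meets $U_{\Gamma'}$, then $\Gamma$ and $\Gamma'$ are nested. In particular, no $n$ distinct sets $U_\Gamma$ have a common point.

Let $\omega_\Gamma$ be the exterior product of a basis of $\Gamma$. By Step 2, there is a constant $C$ independent of $\Gamma$ with
$$U_\Gamma\subset C_\Gamma:=\{g\in\Delta:\ |g\,\omega_\Gamma|\le C\}.$$
Each $C_\Gamma$ is convex, because $|g\omega_\Gamma|^2$ is a nonnegative combination of exponentials of linear functions. The family $(C_\Gamma)$ is locally finite, because the exterior powers of $\Lambda$ are discrete.

Suppose that $U_{\Gamma_1},\dots,U_{\Gamma_k}$ meet, where $\Gamma_1\subsetneq\dots\subsetneq\Gamma_k$. By successively extending independent sets of coordinate functionals, choose
$$\emptyset\ne I_1\subsetneq\dots\subsetneq I_k\subsetneq\{1,\dots,n\}$$
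such that the $I_j$-coordinate of $\omega_{\Gamma_j}$ is nonzero. If $\bigcap_jC_{\Gamma_j}$ contains a line with direction $y$, then $\sum_{i\in I_j}y_i=0$ for each $j$. These are $k$ independent conditions on the trace-zero space.

The hypotheses of (F6) thus hold with $d=n-1$. So $n$ of the sets have a common point, a contradiction.

For each $m$ we have now found $L_m\in\Delta\Lambda$ with core $\{e\}$. Write $c_m=c(L_m)$, and from now on let $S_s$ refer to $L_m$. Proposition 10 gives
$$\mu(K,L_m)\le c_m\int_m^{m+1}\sum_{x\in S_s}\|x\|_K\,ds.\tag{9}$$

**Step 4: the lattices $L_m$ stay in a compact set.**

Let $u$ be an $\ell_1$-shortest nonzero vector of $L_m$. Let $v$ be the order along the prime divisor $\{z^u=1\}$, so that $A(v)=1$.

Split $S_s$ into maximal progressions with difference $u$. A progression with first term $x_0$ and $l$ terms supplies the basis elements $z^{x_0}(z^u-1)^i$, $0\le i<l$. Their average order is $(l-1)/2$. This is at least $m/4$ if the progression meets $\frac s2\lambda B$.

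The body $B$ can be covered by $9^n$ translates of $B/4$. Taking differences within the most populated translate shows that at least $9^{-n}|S_s|$ lattice points lie in $\frac s2\lambda B$. Therefore
$$\sigma_{S_s}(v)\ge9^{-n}\,m|S_s|/4 .$$
Now (1) and (9) give $\mu(B,L_m)\le8\cdot9^n\lambda(L_m)$. On the other hand, $\mu(B,L_m)\ge(\operatorname{vol}B)^{-1/n}$. So $\lambda(L_m)$ is bounded below. By Mahler's compactness criterion, we may pass to a subsequence with $L_m\to L_*$.

**Step 5: the limit.**

Put $R_m=m\lambda(L_m)$, which tends to infinity, and $N_m=(2R_m)^n/n!$. Since $L_m$ converges, Riemann sums give, uniformly in $s\in[m,m+1]$,
$$|S_s|\sim N_m,\qquad \sum_{x\in S_s}\|x\|_K\sim\frac{N_mR_m}{\operatorname{vol}B}\int_B\|x\|_K\,dx .$$
The order of vanishing at $e$ has log discrepancy $n$. Gaussian elimination as in (5), together with (2) for $a_1=\dots=a_n=1$, gives
$$\sigma_{S_s}(\operatorname{ord}_e)\ge(1-o(1))\,\frac n{n+1}\,N_m\cdot2R_m .$$
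So (1) implies $c_mN_mR_m\le\frac{n+1}2+o(1)$. Substituting in (9) and using the continuity of $\mu(K,\cdot)$ proves (8). ∎

### Proof of Theorem 4

Let $X=\Lambda+t$, and suppose that $|x_1\cdots x_n|\ge2^{-n}$ on $X$. It suffices to show that $X\in\Delta(\mathbb Z+\frac12)^n$.

Choose $g_m\in\Delta$ with $g_m\Lambda\to L_*$ as in Proposition 12. Along a subsequence, $g_mX$ converges to a translate $X_*$ of $L_*$, and $|x_1\cdots x_n|\ge2^{-n}$ on $X_*$. By the arithmetic–geometric mean inequality, $\|x\|_1\ge n/2$ on $X_*$, with equality possible only for $x\in\{\pm\frac12\}^n$.

**The limit is $(\mathbb Z+\frac12)^n$.** Suppose that some $q\in\{\pm\frac12\}^n$ is not in $X_*$. Put
$$K=\operatorname{conv}\big(B,\ (1+\varepsilon)\tfrac2nq\big).$$
For small $\varepsilon>0$, the interior of $\frac n2K$ misses $X_*$. Indeed, points of $X_*$ with $\|x\|_1>n/2$ stay outside by discreteness. Every $q'\neq q$ in $\{\pm\frac12\}^n$ stays on the boundary, because the inequality $\langle2q',x\rangle\le n/2$ remains valid on $\frac n2K$.

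Hence $\mu(K,L_*)\ge n/2$. But $K\supsetneq B$, so (8) gives $\mu(K,L_*)<n/2$, a contradiction.

Thus $\{\pm\frac12\}^n\subset X_*$, and so $\mathbb Z^n\subset L_*$. Comparing covolumes gives $X_*=(\mathbb Z+\frac12)^n$.

**The limit is isolated.** Isolation arguments of this kind go back to Birch and Swinnerton-Dyer [BS]. For large $m$ we can write
$$2g_mX=\big\{h\big((I+M)y+b\big):\ y\in(2\mathbb Z+1)^n\big\}.$$
Here $h$ is positive diagonal, $M$ has zero diagonal, and $\det h\,\det(I+M)=1$. Moreover $\delta=\|M\|+|b|\to0$, where $\|M\|$ is the Hilbert–Schmidt norm.

For $y\in\{\pm1\}^n$, the assumed lower bound on the product reads
$$\sum_i\log\big(1+y_i(My+b)_i\big)\ \ge\ \log\det(I+M)=-\tfrac12\operatorname{tr}M^2+O(\delta^3).\tag{10}$$
So the function $y\mapsto\langle My+b,y\rangle$ is at least $-O(\delta^2)$ on $\{\pm1\}^n$. Its mean is zero, so it is $O(\delta^2)$ everywhere on $\{\pm1\}^n$. Reading off its coefficients gives $M+M^{\mathsf T}=O(\delta^2)$. Hence $\operatorname{tr}M^2=-\|M\|^2+O(\delta^3)$.

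Now expand the left side of (10) to second order and average over $y$:
$$-\tfrac12\big(\|M\|^2+|b|^2\big)\ \ge\ \tfrac12\|M\|^2-O(\delta^3).$$
Thus $\delta^2=O(\delta^3)$, which forces $\delta=0$ for large $m$. Then $g_mX=h(\mathbb Z+\frac12)^n$ with $h\in\Delta$, as required. ∎
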